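\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\co}{\colon\thinspace}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\UU}{\mathcal U}
\newcommand{\e}{\varepsilon}
\newcommand{\pl}{\textup{\textsc{pl}}}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Even-dimensional manifolds with no PL spines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 MSC Primary 57Q35, Secondary 30F40, 57K40, 57R65, 57R67.}

\begin{abstract}
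Let $M$ be a closed connected oriented \pl\ manifold of dimension $n\ge 3$. Cappell and Shaneson proved that if $n$ is odd or $M$ is simply connected, then every compact oriented $(n+2)$-manifold homotopy equivalent to $M$ has a \pl\ spine. We show that there are no other such $M$: if $n$ is even and $\pi_1(M)$ is any nontrivial group, then infinitely many compact $(n+2)$-manifolds are simple homotopy equivalent to $M$ and have no \pl\ spine. The obstruction is a twisted $L^2$-signature defect that is insensitive to the singularities of a spine. We also construct a convex cocompact hyperbolic $4$-manifold that is homotopy equivalent to a closed surface and has no \pl\ spine.
\end{abstract}
\maketitle

\section{Introduction}

A \pl\ \emph{spine} of a \pl\ manifold $W$ is a closed manifold $N$, \pl\ embedded in the interior of $W$, whose inclusion is a homotopy equivalence. Local flatness is not required, and $N$ is not prescribed in advance. Manifolds that have the homotopy type of a closed manifold but no \pl\ spine are known as \emph{totally spineless}.

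Suppose that a compact oriented \pl\ manifold $W$ is homotopy equivalent to a closed connected oriented \pl\ manifold $M$ of dimension $n$. In codimension at least three $W$ has a \pl\ spine by the theorem of Browder, Casson, Haefliger, Sullivan and Wall~\cite[Chapter 11]{Wal}. In codimension two Cappell and Shaneson proved the same when $n\ge 3$ is odd, and when $n\ge 4$ is even and $M$ is simply connected, see~\cite{CS76} and~\cite[Theorem 1]{Sha}, and cf.~\cite{KM}. For even $n\ge 4$ and certain fundamental groups they found totally spineless examples~\cite{CS77}. For $n=2$ there are examples of Matsumoto~\cite{Mat75}, in which $M$ is the torus, and of Levine--Lidman~\cite{LL} and Hayden--Piccirillo~\cite{HP}, in which $M$ is the sphere.

These results leave the problem of deciding whether the even-dimensional existence theorem holds for \emph{any} manifold that is not simply connected. To our knowledge it has been open since the 1970s. We settle it with no assumption on the fundamental group.

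\begin{thm}\label{thm: main}
Let $M$ be a closed connected oriented \pl\ manifold of even dimension $n\ge 2$. If $\pi_1(M)$ is nontrivial, then there are infinitely many \pl\ homeomorphism types of compact oriented $(n+2)$-manifolds $W$ that are simple homotopy equivalent to $M$ and have no \pl\ spine. If $M$ is smooth, they can be chosen smooth.
\end{thm}

Together with~\cite{CS76} and~\cite{LL} this gives

\begin{cor}\label{cor: iff}
For a closed connected oriented \pl\ manifold $M$ of dimension $n\ge 2$ the following are equivalent.
\begin{enumerate}[\rm(1)]
\item Every compact oriented \pl\ $(n+2)$-manifold homotopy equivalent to $M$ has a \pl\ spine.
\item Either $n$ is odd, or $n\ge 4$ and $M$ is simply connected.
\end{enumerate}
\end{cor}

Our starting point is an argument of Belegradek and Liu~\cite{BL}. They build a $4$-manifold $W$ by attaching a thickened surface to the $4$-ball along a knot. To exclude a smooth spine they glue its exterior along $\partial W$ to the exterior of the known singular spine, and test the result with Heegaard Floer $d$-invariants. We replace the ball with $S^1\times D^{n+1}$, and glue the exterior of a hypothetical spine to the exterior of $M$ in a second manifold bounded by $\partial W$. The invariant used in~\cite{BL} detects the singularity. Ours has to ignore every possible singularity, and in high dimensions the singular set can be a complicated polyhedron. We show that the difference between the $L^2$-signature and the ordinary signature of the exterior, both twisted by a generic character of the meridian, has this property.

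The same invariant measures how far $W$ is from having a spine. For a closed $n$-manifold $N$ let $c(N)$ be the least number of cells of dimension $n/2$ in a finite complex homotopy equivalent to $N$.

\begin{thm}\label{thm: cells}
For every $k$ the manifold $W$ in Theorem~\ref{thm: main} can be chosen so that $c(N)\ge k$ for each closed oriented \pl\ submanifold $N$ that represents a generator of $H_n(W)$.
\end{thm}

For $n=2$ this is a lower bound on the genus; Floer theoretic bounds for \pl\ surfaces in homology balls appear in~\cite{HSZ}. If $\pi_1(M)$ has an element of infinite order, we can also arrange that no finite cover of $W$ has a \pl\ spine, see Remark~\ref{rmk: covers}. We make no claim about wild topological spines, which can exist when \pl\ spines do not~\cite{Mat79}.

The hyperbolic $4$-manifolds with surface fundamental group constructed in~\cite{GLT, Kui} come with \pl\ spines, and it is shown in~\cite{BL} that some of them have no smooth spine. Our obstruction shows that a hyperbolic metric does not guarantee even a singular one.

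\begin{thm}\label{thm: hyperbolic}
There is an oriented convex cocompact real hyperbolic $4$-manifold that is homotopy equivalent to a closed oriented surface and has no \pl\ spine.
\end{thm}

Several ingredients are borrowed. The use of hermitian forms over group rings to obstruct spines goes back to~\cite{Mat75, CS77}, and when $M$ is the torus our manifolds have the same shape as Matsumoto's. The knots that we need are made by the surgery methods of Levine~\cite{Lev} and Wall~\cite{Wal}. We use $L^2$-signatures as in Cochran--Orr--Teichner~\cite{COT}, and the passage to an acyclic group in Proposition~\ref{prop: closed} is an idea of Weinberger, see~\cite{CW, LS}. Reflections in a necklace of balls are taken from~\cite[Section 6]{GLT}.

Section~\ref{sec: signatures} recalls $L^2$-signatures and proves a semicontinuity lemma that is valid for all countable groups. In Section~\ref{sec: exteriors} we show that the signature defect vanishes for codimension two submanifolds of closed manifolds, and in Section~\ref{sec: obstruction} we turn this into an obstruction to spines. The examples are built in Section~\ref{sec: surgeries}. Theorems~\ref{thm: main} and~\ref{thm: cells} and Corollary~\ref{cor: iff} are proved in Section~\ref{sec: loops}, and Theorem~\ref{thm: hyperbolic} in Section~\ref{sec: necklaces}.

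\section{Twisted $L^2$-signatures}\label{sec: signatures}

From now on $n=2m-2$ with $m\ge 2$, and $\e=(-1)^m$. Manifolds and submanifolds are \pl, and $S^1$ is the unit circle in $\CC$.

Let $G$ be a countable group, and let $\UU=\UU G$ be the algebra of operators affiliated with its von Neumann algebra. We need the following facts, for which see~\cite[Chapter 8]{Luc} and~\cite[Section 5]{COT}. The ring $\UU$ is a $\CC$-algebra with involution that contains $\CC G$, and it equals $\CC$ if $G$ is trivial. It is von Neumann regular, so the kernel and the image of a homomorphism between finitely generated projective modules are direct summands. All $\UU$-modules below are finitely generated and projective. They have a real valued dimension, which is additive, is positive on nonzero modules, and equals $1$ on $\UU$.

A hermitian form on such a module has a real valued signature. If the form is given by a self-adjoint matrix, this is the von Neumann trace of its positive spectral projection minus that of the negative one. The signature is additive, vanishes on nonsingular forms with a lagrangian, and is bounded in absolute value by the dimension of the module modulo the radical. Dimension and signature are unchanged by induction along an inclusion of groups.

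Let $X$ be a compact polyhedron with maps $\psi\co X\to BG$ and $\varphi\co X\to S^1$. They determine a finite free chain complex over $\Z[G\times\Z]=\Z G[t^{\pm1}]$. For $\omega\in S^1$ the substitution $t\mapsto\omega$ is a homomorphism of rings with involution $\Z G[t^{\pm1}]\to\UU$, and we denote the resulting homology by $H_*(X;\UU_\omega)$. For $\omega=1$ the map $\varphi$ plays no role, and we write $H_*(X;\UU)$.

If $X$ is a compact oriented $2m$-manifold, the intersection form on $H_m(X;\UU_\omega)$ is $\e$-hermitian. We make it hermitian by multiplying it by $i$ when $m$ is odd, and denote its signature by $\sigma_G(X,\omega)$. For the trivial group we get the usual twisted signature $\sigma_1(X,\omega)\in\Z$. These invariants change sign with the orientation and have the following standard properties.
\begin{enumerate}[(S1)]
\item If $X$ is the boundary of a compact oriented manifold over which $\psi$ and $\varphi$ extend, then $\sigma_G(X,\omega)=0$.
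\item $\sigma_G$ is additive under gluing along unions of boundary components.
\item $\sigma_G$ does not change when $G$ is replaced by a larger countable group. In particular, $\sigma_G=\sigma_1$ if $\psi$ is constant.
\item If $F$ is a union of components of $\partial X$, then $|\sigma_G(X,\omega)|\le\dim H_m(X,F;\UU_\omega)$.
\end{enumerate}
Indeed, short exact sequences of our modules split, so (S1) and (S2) follow from Poincar\'e duality just as they do over a field, cf.~\cite[Section 5]{COT}. Property (S3) is invariance under induction, and (S4) holds because the image of $H_m(F;\UU_\omega)$ lies in the radical.

\begin{lem}\label{lem: generic}
If $C$ is a finite chain complex of finitely generated free $\Z G[t^{\pm1}]$-modules, then for all but countably many $\omega\in S^1$ and all $j$
\[\dim H_j(C;\UU_\omega)\le\dim H_j(C;\UU_1).\]
\end{lem}
\begin{proof}
Write $\rk$ for the dimension of the image. The dimension of the $j$th homology is the number of basis elements of $C_j$ minus $\rk\partial_j+\rk\partial_{j+1}$. Hence it suffices to show that a matrix $D(t)$ over $\Z G[t^{\pm1}]$ satisfies $\rk D(\omega)\ge\rk D(1)$ outside a countable set. Multiplying by a power of $t$ we may assume that $D$ is a polynomial in $t$.

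Let $V$ be a complement to the kernel of $D(1)\co\UU^a\to\UU^b$. Since the image of $D(1)$ is a summand, there is $q\co\UU^b\to V$ with $qD(1)\vert_V=\mathrm{id}$. Thus
\[qD(\omega)\vert_V=\mathrm{id}-\sum_{j=1}^d(\omega-1)^jB_j\]
for some $d\ge1$ and some endomorphisms $B_j$ of $V$ that do not depend on $\omega$. Define an endomorphism $B$ of $V^d$ by
\[B(v_0,\dots,v_{d-1})=\Bigl(v_1,\dots,v_{d-1},\ \sum_{j=1}^dB_jv_{d-j}\Bigr).\]
If $\omega\neq1$ and $D(\omega)$ kills a nonzero $v\in V$, then $(v,uv,\dots,u^{d-1}v)$ is an eigenvector of $B$ with eigenvalue $u=(\omega-1)^{-1}$. The submodules $\ker(B-u)$, $u\in\CC$, are linearly independent, so the dimensions of any finitely many of them add up to at most $d\dim V$. Therefore only countably many are nonzero. For the remaining $\omega$ the map $D(\omega)$ is injective on $V$, and $\rk D(\omega)\ge\dim V=\rk D(1)$.
\end{proof}

\section{Signatures of codimension two exteriors}\label{sec: exteriors}

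Let $X$ be a compact oriented manifold, and let $Q$ be a compact codimension two submanifold with $Q\cap\partial X=\partial Q$. It need not be connected or locally flat. Triangulate $X$ so that $Q$ is a full subcomplex. A \emph{meridian} is the link in $X$ of a top-dimensional simplex of $Q$. A \emph{marking} of $(X,Q)$ is a map $\varphi\co X\setminus Q\to S^1$ that has degree $\pm1$ on every meridian.

Let $\lambda\co X\to[0,1]$ be the simplicial map that sends the vertices of $Q$ to $0$ and all other vertices to $1$. Then $\lambda^{-1}[0,\frac12]$ is a regular neighborhood of $Q$. We call $E=\lambda^{-1}[\frac12,1]$ the \emph{exterior} and $F=\lambda^{-1}(\frac12)$ the \emph{frontier}. Both are compact manifolds, and $\partial E=F\cup(E\cap\partial X)$.

In the next lemma it is essential that $\psi$ is defined on all of $X$.

\begin{lem}\label{lem: frontier}
Let $(X,Q)$ be a marked pair with a map $\psi\co X\to BG$. If $\omega\in S^1$ is transcendental, then $H_*(F;\UU_\omega)=0$.
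\end{lem}
\begin{proof}
For a simplex $\tau$ of $Q$ let $O_\tau$ be its open star in $X$. The frontier is a deformation retract of $\lambda^{-1}(0,1)$, which is the union of the sets $O_v\setminus Q$ over the vertices $v$ of $Q$. As $Q$ is full, every nonempty intersection of these sets has the form $O_\tau\setminus Q$. By the Mayer--Vietoris sequence it is enough to prove that $H_*(O_\tau\setminus Q;\UU_\omega)=0$. Since $O_\tau$ is contractible, $\psi$ is null-homotopic on it, so this module is $H_*(O_\tau\setminus Q;\CC_\omega)\otimes_\CC\UU$.

The space $O_\tau\setminus Q$ is homotopy equivalent to $\Lk(\tau,X)\setminus\Lk(\tau,Q)$. This is the complement of a codimension two sphere in a sphere, or of a proper codimension two ball in a ball. It has the homotopy type of a finite complex, and by Alexander duality it is a homology circle whose first homology is generated by a meridian. Hence $\varphi$ restricts to an integral homology equivalence $O_\tau\setminus Q\to S^1$. The algebraic mapping cone of this restriction is, up to homotopy, a finite free complex over $\Q[t^{\pm1}]$ that is acyclic at $t=1$. It is therefore acyclic over the field $\Q(t)\cong\Q(\omega)$. It remains to note that $H_*(S^1;\CC_\omega)=0$.
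\end{proof}

Suppose that $\dim X=2m$, that $Q$ is closed, and that we are given a marking and a map $\psi\co X\to BG$. The \emph{signature defect} is
\[\delta(X,Q;\omega)=\sigma_G(E,\omega)-\sigma_1(E,\omega).\]
It does not depend on the triangulation, by uniqueness of regular neighborhoods.

\begin{prop}\label{prop: closed}
If $X$ is closed and $\omega$ is transcendental, then $\delta(X,Q;\omega)=0$.
\end{prop}
\begin{proof}
Every countable group embeds in a countable group with the integral homology of a point~\cite{BDH}. By (S3) we may assume that $G$ is such a group. Then the suspension $\Sigma$ of $BG$, obtained from $BG\times[-1,1]$ by collapsing the ends to two poles, is simply connected and acyclic, and hence contractible.

Set $\psi_0=\psi$, and let $\psi_1\co X\to BG$ be constant. We construct a cobordism of marked pairs between these two maps. Let $\Delta=[-1,1]\times[0,1]$, with coordinates $(u,v)$. Since $\Sigma$ is contractible, there is a map $H\co X\times\Delta\to\Sigma$ that sends $u=\pm1$ to the poles and satisfies
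\[H(x,u,v)=[\psi_0(x),u]\ \text{ for } v\le\tfrac13,\qquad H(x,u,v)=[\psi_1(x),u]\ \text{ for } v\ge\tfrac23.\]
Approximate the composite of $H$ with the height function $\Sigma\to[-1,1]$, to within $\frac14$, by a \pl\ function $h$ that still equals $u$ wherever $H$ was prescribed. Triangulate $X\times\Delta$ so that $Q\times\Delta$ is a subcomplex and $h$ is linear on simplices. Pick $a\in(-\frac12,\frac12)$ that is not the value of $h$ at a vertex, and set
\[X'=h^{-1}(a),\qquad Q'=X'\cap(Q\times\Delta).\]
Over a small interval around $a$ the function $h$ is a product, compatibly with all subcomplexes. Hence $X'$ is a compact oriented $(2m+1)$-manifold, and $Q'$ is a codimension two submanifold whose meridians are meridians of $Q\times\Delta$. The boundary of $(X',Q')$ consists of the two copies $(X,Q)\times\{a\}\times\{0,1\}$ of $(X,Q)$. The marking of $(X,Q)$ pulls back under the projection $X'\to X$ to a marking of $(X',Q')$. As $H(X')$ misses the poles, it projects to $BG$. This gives a map $X'\to BG$ that restricts to $\psi_0$ and $\psi_1$ on the two copies of $X$.

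The boundary of the exterior of $Q'$ is the union of its frontier $F'$ and two oppositely oriented copies of $E$. By Lemma~\ref{lem: frontier} we have $\sigma_G(F',\omega)=0$. Now (S1) and (S2) show that $\sigma_G(E,\omega)$ is the same for $\psi_0$ and $\psi_1$. For $\psi_1$ it equals $\sigma_1(E,\omega)$ by (S3).
\end{proof}

\section{Spines, exteriors, and the signature defect}\label{sec: obstruction}

Let $W$ be a compact oriented $2m$-manifold homotopy equivalent to a closed connected oriented $n$-manifold $M$. Thus $H^2(W,\partial W)\cong H_n(W)\cong\Z$. A \emph{test pair} for $W$ is a $2m$-dimensional pair $(U,Q)$ with $Q$ closed and $\partial U=\partial W$, together with
\begin{itemize}
\item a marking $\varphi$ of $(U,Q)$ such that the coboundary of $[\varphi\vert_{\partial W}]\in H^1(\partial W)$ generates $H^2(W,\partial W)$, and
\item a map $\psi\co W\cup_{\partial W}U\to BG$.
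\end{itemize}

\begin{thm}\label{thm: obstruction}
Let $(U,Q)$ be a test pair for $W$, and let $N$ be a closed oriented submanifold of the interior of $W$ that represents a generator of $H_n(W)$. Then for all but countably many $\omega\in S^1$
\[|\delta(U,Q;\omega)|\ \le\ \dim H_m(W,N;\UU)+\dim H_m(W,N;\CC)\ \le\ 2c(N).\]
In particular, if $W$ has a \pl\ spine, then $\delta(U,Q;\omega)=0$ for all but countably many $\omega$.
\end{thm}
\begin{proof}
We first extend $\varphi\vert_{\partial W}$ to a marking of $(W,N)$. Let $\nu\in H^2(W,W\setminus N)\cong H_n(N)$ be dual to the fundamental class. It takes the value $\pm1$ on every meridian disk. After a change of sign, its image in $H^2(W,\partial W)$ is the coboundary of $[\varphi\vert_{\partial W}]$. Hence $\nu$ vanishes in $H^2(W)$, and is the coboundary of some $\alpha\in H^1(W\setminus N)$. The class $\alpha\vert_{\partial W}-[\varphi\vert_{\partial W}]$ has zero coboundary, so it extends over $W$. Subtracting the extension from $\alpha$ gives a class that extends $[\varphi\vert_{\partial W}]$ and is $\pm1$ on meridians. By homotopy extension it is represented by the required marking.

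Now $(W\cup-U,\,N\sqcup Q)$ is a closed marked pair with a map to $BG$. Its exterior is obtained by gluing the exteriors of $N$ and $Q$ along $\partial W$. Proposition~\ref{prop: closed} and (S2) give
\[\delta(U,Q;\omega)=\delta(W,N;\omega)\]
for transcendental $\omega$. Let $E$ and $F$ be the exterior and the frontier of $N$ in $W$. By (S4), Lemma~\ref{lem: generic}, and excision, for all but countably many $\omega$
\[|\sigma_G(E,\omega)|\le\dim H_m(E,F;\UU_\omega)\le\dim H_m(E,F;\UU)=\dim H_m(W,N;\UU).\]
The same holds for the trivial group, and the first inequality follows.

The composite $N\to W\simeq M$ has degree $\pm1$. By Poincar\'e duality it is onto on homology with any local coefficients pulled back from $M$. Hence $H_m(W,N;\UU)$ injects into $H_{m-1}(N;\UU)$, whose dimension is at most $c(N)$ because $m-1=n/2$. The same applies to $\CC$, which proves the second inequality.

Finally, a spine $N$ is an orientable $n$-manifold that represents a generator of $H_n(W)$, and the homology of $(W,N)$ vanishes with any local coefficients.
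\end{proof}

\section{Surgeries on links and knots in $S^1\times S^n$}\label{sec: surgeries}

Set $T=S^1\times D^{n-1}$, and fix its orientation. Consider the $(2m-1)$-manifold
\[Y=\partial(T\times D^2)=(\partial T\times D^2)\cup(T\times S^1)\cong S^1\times S^n.\]
The group $\pi_1(T\times S^1)$ is free abelian on the core $s$ of $T$ and the circle factor $t$. Put $x=(t-1)+\e(t^{-1}-1)$ and
\begin{equation}\label{eq: matrix}
A(s,t)=\begin{pmatrix}x&1\\ \e&(2-s-s^{-1})\,x\end{pmatrix}.
\end{equation}
The \emph{Hopf link} is the standard framed link of two $(m-1)$-spheres in a $(2m-1)$-ball along which the $m$-handles of $S^m\times S^m$ are attached. Surgery on it does not change the ambient manifold.

\begin{lem}\label{lem: link}
There is a smooth framed link $L$ of two $(m-1)$-spheres in the interior of $T\times S^1$, each null-homotopic in $T\times S^1$, with the following properties.
\begin{enumerate}[\rm(a)]
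\item As a framed link in $Y$, it is isotopic to a Hopf link.
\item The trace of the surgery on $L$ in $T\times S^1$ contains two immersed $m$-spheres, one running once over each handle, whose intersection matrix over $\Z[s^{\pm1},t^{\pm1}]$ is $A(s,t)$.
\end{enumerate}
\end{lem}
\begin{proof}
Start with a Hopf link in a small ball in $T\times S^1$, whose matrix is $\left(\begin{smallmatrix}0&1\\ \e&0\end{smallmatrix}\right)$. We change it by regular homotopies that carry the framings along and keep the two components disjoint from each other. At every stage each $m$-sphere is the union of the original spanning disk, the track of the homotopy, and the core of the handle, and it has trivial normal bundle.

Recall the basic move from the proof of~\cite[Theorem 5.8]{Wal}; for $m=2$ it is a crossing change. Given an arc from a component to itself that represents $g\in\pi_1(T\times S^1)$, push a thin finger of the component along the arc and through the component. The track acquires one double point with label $g$, and either sign can be realized. The corresponding diagonal entry of the matrix changes by $\pm(g+\e g^{-1})$, and the other entries are unchanged.

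Apply such a move with label $g$ and sign $-\eta$, where $\eta=\pm1$, to a link $L_1$, and call the result $L_2$. The move is undone by a move along a short arc $\beta$ joining the two sheets that have just crossed, which has label $g$ and sign $\eta$. Drag the middle of $\beta$ through $(T\times S^1)\setminus L_2$ towards $\partial T\times S^1$, and then across a disk $\{y\}\times D^2$ with $y\in\partial T$. This isotopy takes place in $Y\setminus L_2$. It ends in an arc $\beta'$ in the interior of $T\times S^1$, and we choose the direction so that $\beta'$ represents $gt$. Extend it to an isotopy of $Y$ that is fixed near $L_2$, and use it to transport the move along $\beta$ to a move along $\beta'$. The new move takes place in $T\times S^1$ and has label $gt$ and sign $\eta$. Its result $L_3$ is isotopic in $Y$, as a framed link, to the result of the move along $\beta$, and hence to $L_1$.

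Passing from $L_1$ to $L_3$ thus preserves (a), and it adds
\[\eta\bigl(g(t-1)+\e g^{-1}(t^{-1}-1)\bigr)\]
to one diagonal entry. Perform this operation on the first component with $(\eta,g)=(1,1)$. Perform it on the second component twice with $(1,1)$, once with $(-1,s)$, and once with $(-1,s^{-1})$. The resulting matrix is \eqref{eq: matrix}.
\end{proof}

By (a) the surgery on $L$ turns $Y$ into another copy of $S^1\times S^n$. We regard this copy as the boundary of $P=S^1\times D^{n+1}$. Since $L$ misses $\partial T\times D^2$, the latter is a submanifold of $\partial P$. Its core $K=\partial T\times\{0\}$ is a knotted $S^1\times S^{n-2}$ in $S^1\times S^n$, and is a two-component link if $n=2$. It will play the part that the singularity knot plays in~\cite{BL}.

Let $M$ be a closed connected oriented $n$-manifold, and let $\iota_1,\dots,\iota_r\co T\to M$ be disjoint embeddings. Denote the class of the $j$th core by $\gamma_j\in\pi_1(M)$, and let $\eta_j=\pm1$ according as $\iota_j$ preserves or reverses orientation. Let $M_0$ be the complement in $M$ of the interiors of the $\iota_j(T)$. We define two compact oriented $2m$-manifolds.
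\begin{itemize}
\item $W$ is obtained from $M_0\times D^2$ by attaching $r$ copies of $P$, the $j$th one along $\partial T\times D^2\subset\partial P$ by $\iota_j\times\mathrm{id}$.
\item $U$ is obtained from $M\times D^2$ by attaching $m$-handles along the $r$ framed links $(\iota_j\times\mathrm{id})(L)\subset M\times S^1$.
\end{itemize}
Both are bounded by the result of surgery on these links in $M\times S^1$. If $M$ and the $\iota_j$ are smooth, then so is $W$. We identify $M$ with $M\times\{0\}\subset U$, and set $J=\{e^{i\theta}:\frac\pi3<\theta<\frac{2\pi}3\}$.

\begin{prop}\label{prop: computation}
The manifold $W$ is simple homotopy equivalent to $M$. Every homomorphism $\psi$ from $\pi_1(M)$ to a countable group $G$ makes $(U,M)$ a test pair for $W$, and for $\omega\in J$
\[\delta(U,M;\omega)=\sum_{j=1}^r\eta_j\,f(\psi(\gamma_j),\omega),\]
where $f(1,\omega)=0$, and $f(g,\omega)\le-\frac23$ for every $g\ne1$ in $G$.
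\end{prop}
\begin{proof}
The components of $L$ are null-homotopic in $T\times S^1$. Hence the projection $M\times D^2\to M$ extends to a map $p\co U\to M$ that sends the $j$th pair of handles into $\iota_j(T)$. Likewise the angular coordinate on $M\times(D^2\setminus\{0\})$ extends to a marking $\varphi$ of $(U,M)$.

The boundary of the $j$th copy of $P$ is a subset of $U$, and $p$ restricts to a map $\partial P\to\iota_j(T)\simeq S^1$. This map is onto on fundamental groups because $\partial P$ contains $\partial T\times\{0\}$. Since $\pi_1(\partial P)=\pi_1(P)=\Z$, it extends to a homotopy equivalence $P\to\iota_j(T)$, which is simple as $\mathrm{Wh}(\Z)=0$. These extensions and the projection $M_0\times D^2\to M_0$ fit together into a map $W\to M$ that agrees with $p$ on the boundary. It is a simple homotopy equivalence on the pieces and on their intersections, and hence on $W$ by the sum theorem~\cite[\S23]{Coh}.

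Composing with the map $M\to BG$ given by $\psi$ we get a map $W\cup U\to BG$. The coboundary of $[\varphi\vert_{\partial W}]$ takes the value $\pm1$ on a disk $\{y\}\times D^2$ with $y$ in the interior of $M_0$, so it generates $H^2(W,\partial W)\cong\Z$. Thus $(U,M)$ is a test pair.

The exterior $Z$ of $M$ in $U$ is $M\times S^1\times[0,1]$ with $2r$ handles attached. For $\omega\neq1$ we have $H_*(M\times S^1;\UU_\omega)=0$, because the chain complex is the mapping cone of multiplication by $\omega-1$. So $H_m(Z;\UU_\omega)$ is free on the $2r$ spheres provided by Lemma~\ref{lem: link}(b), and the intersection form is the orthogonal sum of the matrices $\eta_jA(\psi(\gamma_j),\omega)$. Let $f(g,\omega)$ be the signature of $A(g,\omega)$ over $\UU$, with the factor $i$ understood for odd $m$. By the spectral theorem
\begin{equation}\label{eq: integral}
f(g,\omega)=\int_{S^1}\operatorname{sign}A(z,\omega)\,d\mu_g(z).
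\end{equation}
Here $\mu_g$ is the uniform probability measure on the $d$th roots of unity if $g$ has finite order $d$, and on $S^1$ if $g$ has infinite order.

For $\omega=e^{i\theta}\in J$ set $b=2-2\cos\theta$ if $m$ is even, and $b=2\sin\theta$ if $m$ is odd. In both cases $b>1$. The hermitian matrix in \eqref{eq: integral} has diagonal entries $-b$ and $-b|1-z|^2$, and its off-diagonal entries have modulus one. Its signature is therefore $-2$, $-1$, or $0$ according as $b|1-z|$ is greater than, equal to, or less than $1$. In particular $f(1,\omega)=0$. Hence $\sigma_1(Z,\omega)=0$, which gives the formula for $\delta$.

Suppose that $g\ne1$, and let $w$ be the $\mu_g$-measure of the set $\{|1-z|\ge1\}$. Then
\[2=\int|1-z|^2\,d\mu_g\le(1-w)+4w,\]
so $w\ge\frac13$. The integrand in \eqref{eq: integral} is nonpositive and equals $-2$ on this set. Thus $f(g,\omega)\le-\frac23$.
\end{proof}

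\section{Essential loops and PL spines}\label{sec: loops}

\begin{proof}[Proof of Theorems~\ref{thm: main} and~\ref{thm: cells}]
As $\pi_1(M)\neq1$, there is an embedded circle in $M$ that is not null-homotopic. Since $M$ is orientable, the circle has a neighborhood $S^1\times D^{n-1}$. For $r\ge1$ choose $r$ disjoint orientation-preserving embeddings of $T$ into this neighborhood whose cores are parallel to the circle. If $M$ is smooth, choose them smooth. Let $W_r$ and $U_r$ be the manifolds of Section~\ref{sec: surgeries}, and let $\psi$ be the identity of $G=\pi_1(M)$. By Proposition~\ref{prop: computation} the manifold $W_r$ is simple homotopy equivalent to $M$, and
\[|\delta(U_r,M;\omega)|\ge\tfrac{2r}3\quad\text{for all }\omega\in J.\]
Since $J$ is uncountable, Theorem~\ref{thm: obstruction} shows that $W_r$ has no \pl\ spine. It also shows that $c(N)\ge r/3$ for every closed oriented submanifold $N$ representing a generator of $H_n(W_r)$, as we may push $N$ into the interior along a collar. Taking $r\ge3k$ proves Theorem~\ref{thm: cells}.

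Some such $N$ exists: represent the dual class by a map from $W_r/\partial W_r$ to a complex projective space, and take the transverse preimage of a hyperplane that misses the base point. Hence the minimum of $c(N)$ is a finite \pl\ invariant of $W_r$. It tends to infinity with $r$, so the $W_r$ fall into infinitely many \pl\ homeomorphism types.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: iff}]
That (2) implies (1) is the theorem of Cappell and Shaneson quoted in the introduction. If (2) fails, then either $n$ is even and $\pi_1(M)\neq1$, or $M=S^2$. In the first case (1) fails by Theorem~\ref{thm: main}. In the second case it fails by~\cite{LL}, which gives compact smooth $4$-manifolds homotopy equivalent to $S^2$ with no \pl\ spine.
\end{proof}

\begin{rmk}\label{rmk: covers}
Suppose that the circle represents an element $\gamma$ of infinite order. By \eqref{eq: integral} the function $f(\gamma,\omega)$ is then continuous and nonconstant on $J$. A subgroup $G'\le\pi_1(M)$ of finite index $d$ determines a cover of $W_r$, and the corresponding cover of $(U_r,M)$ is a test pair for it, with group $G'$. Restriction to $G'$ multiplies von Neumann traces by $d$, and $\sigma_1$ is always an integer. So the defect of the new test pair lies in $dr\,f(\gamma,\omega)+\Z$, and it is nonzero on a nonempty open subset of $J$. Thus no finite cover of $W_r$ has a \pl\ spine.
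\end{rmk}

\section{Necklaces and hyperbolic $4$-manifolds}\label{sec: necklaces}

In this section $n=2$. Thus $T$ is an annulus, $P=S^1\times D^3$, and $K$ is a smooth link in $S^1\times S^2$ with tubular neighborhood $\partial T\times D^2$. The map $\partial P\to T$ in the proof of Proposition~\ref{prop: computation} shows that each of the two components of $K$ generates $\pi_1(\partial P)$.

Identify $P$ with the quotient of $(\R^3\times[0,\infty))\setminus\{0\}$ by multiplication by $2$, which is an isometry of the upper half-space model of $\mathbb H^4$. Each component of $K$ lifts to a smooth embedded curve $\xi\co\R\to\R^3\setminus\{0\}$ with $\xi(u+1)=2\xi(u)$.

\begin{lem}\label{lem: necklace}
For every sufficiently large even $a$ there is, for each of the two curves, a sequence of closed round balls $B_j\subset\R^3\setminus\{0\}$, $j\in\Z$, such that $B_{j+a}=2B_j$ and
\begin{enumerate}[\rm(a)]
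\item consecutive balls in a sequence have orthogonal boundaries, and any other two distinct balls are disjoint;
\item the two polygonal lines through the consecutive centers project to a link isotopic to $K$.
\end{enumerate}
\end{lem}
\begin{proof}
For small $\rho>0$ let $B(u)$ be the ball with center $\xi(u)$ and radius $\rho|\xi(u)|$. The boundaries of $B(u)$ and $B(u')$ are orthogonal if
\[\frac{|\xi(u')-\xi(u)|}{\sqrt{|\xi(u)|^2+|\xi(u')|^2}}=\rho.\]
The left side vanishes at $u'=u$, has positive right derivative in $u'$ there, and is unchanged when $1$ is added to both $u$ and $u'$. So the first solution $u'>u$ depends continuously on $(u,\rho)$, and $u'-u$ lies between two fixed positive multiples of $\rho$. By the intermediate value theorem, for large $a$ there is $\rho$ comparable to $1/a$ for which $a$ iterations of $u\mapsto u'$ lead from $0$ to $1$. These iterates and their integer translates give the balls $B_j$.

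As $a\to\infty$ the curves become straight at the scale of the balls, uniformly by periodicity, and the distance between consecutive centers tends to $\sqrt2$ times the radius. Since $2\sqrt2>2$ and $K$ is compact and embedded, (a) and (b) hold for large $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: hyperbolic}]
Erect a hemisphere over every ball of Lemma~\ref{lem: necklace}. Let $h(x)$ be the height of the highest hemisphere over $x\in\R^3$, and set $h(x)=0$ if there is none. The function $h$ is continuous, and $h(2x)=2h(x)$. Let $C$ be the quotient of
\[\{(x,y)\in\R^3\times[0,\infty):y\ge h(x)\}\setminus\{0\}\]
by multiplication by $2$. The space $C$ is compact, and its part where $y>0$ is a complete hyperbolic manifold with totally geodesic faces and right-angled corners. The faces form two cycles of length $a$, and only consecutive faces meet. Call a face even or odd according to the parity of its index. Double $C$ along the even faces, and then double the result along the doubles of the odd faces. We get a compact smooth manifold $W'$, which is a complete hyperbolic $4$-manifold together with its conformal boundary. In particular, the interior of $W'$ is convex cocompact.

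To identify $W'$, note that $(x,y)\mapsto(x,y-h(x))$ induces a homeomorphism $C\to P$. It takes the face over $B_j$ to the part of $B_j$ between the planes of the two circles $\partial B_j\cap\partial B_{j\pm1}$. This is a convex $3$-cell. It meets its two neighbors in disjoint disks, and the polygonal line crosses it in an unknotted arc joining the centers of these disks. Thus the cells form a tubular neighborhood of the polygonal link, cut along meridian disks. By Lemma~\ref{lem: necklace}(b) we can adjust the homeomorphism so that the faces become the sets $e\times D^2\subset\partial T\times D^2$, where the arcs $e$ divide each circle of $\partial T$ into $a$ parts.

Double $T$ in the same way, first along the even arcs and then along the odd ones. The result is a closed connected orientable surface $M$ made of four copies of $T$. An orientation of $M$ agrees with that of $T$ on two of the copies and disagrees on the other two. Shrinking each copy into its interior gives disjoint embeddings $\iota_1,\dots,\iota_4\co T\to M$ with $\eta_1=\eta_2=1$ and $\eta_3=\eta_4=-1$. Let $W$ and $U$ be the corresponding manifolds of Section~\ref{sec: surgeries}. Then $W$ is made of four copies of $P$, each with an external collar on $\partial T\times D^2$, and these are glued along the sets $e\times D^2$ exactly as the four copies of $C$ are glued in $W'$. Hence $W'$ is homeomorphic to $W$. In particular, $W'$ is orientable and homotopy equivalent to $M$.

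The four copies of a collar of one circle of $\partial T$ form a connected subsurface of $M$. So $M_0$ has two components, and each annulus $\iota_j(T)$ joins one to the other. It follows that some loop in $M$ crosses $\iota_1(T)$ and $\iota_2(T)$ once each and misses the other two annuli. The mod $2$ intersection number with this loop is a homomorphism $\psi\co\pi_1(M)\to\Z/2$ that is nontrivial on $\gamma_1,\gamma_2$ and trivial on $\gamma_3,\gamma_4$. By Proposition~\ref{prop: computation}
\[\delta(U,M;\omega)\le-\tfrac43\quad\text{for all }\omega\in J.\]
The homeomorphism of $3$-manifolds $\partial W'\to\partial W$ is homotopic to a \pl\ homeomorphism~\cite{Moi}, and the remaining conditions on a test pair are homotopy theoretic. So $(U,M)$ is also a test pair for $W'$ with the \pl\ structure induced by its smooth structure. By Theorem~\ref{thm: obstruction} the interior of $W'$ contains no \pl\ spine.
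\end{proof}

\end{document}
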